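# Optimal Path-Reporting Distance Oracles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$, every weighted undirected $n$-vertex graph has a path-reporting distance oracle with stretch $2k-1$, size $O(n^{1+1/k})$ and query time $O(1)$. This matches Chechik's bounds for oracles that report only distances, and it settles an open problem of Elkin and Shabat. The construction builds on the stretch-friendly partitions that Bezdrighin et al. introduced for distributed ultra-sparse spanners.

## 1. Introduction

A *path-reporting distance oracle* (PRDO) with stretch $\alpha$ takes two vertices $u,v$ and returns a $u$–$v$ path $P$ of length at most $\alpha\,d(u,v)$. Its *query time* excludes the $O(|P|)$ time needed to list the edges of $P$. Size is measured in words, and a word holds a vertex name, a pointer or a distance. Reported paths may repeat vertices; loops can be erased within the same $O(|P|)$ time.

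For oracles that do not report paths, Chechik [Che15] obtained stretch $2k-1$, size $O(n^{1+1/k})$ and query time $O(1)$. The best known bounds for PRDOs are below; see also [EP16, NS24]. Here $\tau=\lceil k\log\log n/\log n\rceil$, and $O(\cdot)$ is omitted in the last two columns.

| Reference | Stretch | Size | Query time |
|---|---|---|---|
| Thorup–Zwick [TZ05] | $2k-1$ | $kn^{1+1/k}$ | $k$ |
| Wulff-Nilsen [WN13] | $2k-1$ | $kn^{1+1/k}$ | $\log k$ |
| Chechik–Lifshitz [CL26] | $2k-1$ | $kn^{1+1/k}$ | $\log\log k$ |
| Elkin–Shabat [ES23] | $(4+\varepsilon)k$ | $\lceil \frac{k\log\log n\,\log\log\log n}{\log n}\rceil n^{1+1/k}$ | $\log k$ |
| Elkin–Shabat [ES23] | $O(k)$ | $\tau n^{1+1/k}$ | $1+\log\tau$ |
| Chechik–Zhang [CZ24] | $12k$ | $n^{1+1/k}$ | $\log\log k$ |
| **This paper** | $2k-1$ | $n^{1+1/k}$ | $1$ |

Elkin and Shabat [ES23, §1.2] call the existence of a PRDO with stretch $2k-1$, size $O(n^{1+1/k})$ and small query time "an outstanding open problem". We construct one.

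**Theorem 1.** For every integer $k\ge1$, every undirected $n$-vertex graph with nonnegative weights has a PRDO with stretch $2k-1$ and size $O(n^{1+1/k})$. It returns the length of its path $P$ in $O(1)$ worst-case time and lists $P$ in $O(|P|)$ further time. The hidden constants are absolute, and the construction takes expected polynomial time.

Under Erdős's girth conjecture this size is optimal for PRDOs ([Che15]; see [ES23, §1.1]). Taking $k=\lceil\log n\rceil$ gives linear size, logarithmic stretch and constant query time, which is also new.

**Approach.** Bezdrighin et al. [BEG+22] contract a *stretch-friendly partition*, which divides the number of vertices by $t$ and multiplies the stretch by $O(t)$. Such partitions have been used to shrink PRDOs at a cost in stretch [ES23]. We use all values of $t$ together and avoid that cost.

Level $j$ of our oracle deals with balls of $n^{(4/5)^j}$ vertices. This leaves exponentially growing slack in the stretch, which pays for contraction with $t=(j+1)^2$. The sizes of the levels then form a convergent series.

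These levels handle everything except $O(1)$ distance scales per vertex (§4). The remaining pairs are handled by landmarks (§5) or by local covers (§7). Where these two methods meet, there is a narrow range of distances in which neither has any slack. A separate argument gives stretch $2k-1$ there (§6).

**Other borrowed ideas.** We adapt the following, and prove the versions we need:

- random shifts [MPX13, EN18, FGV21] and ball growing [HZ96];
- density nets [CDG06];
- counting intersections of shortest paths [CE06, EP16];
- peeling off padded vertices and answering by lowest common ancestors [MN07];
- the hopset analysis of [HP19], used for approximate preservers in [KP22, ES23].

The split between about $\sqrt n$ landmarks and a local structure is inspired by [Che15].

We use three results as black boxes: the Thorup–Zwick oracle in the table, linear-size static dictionaries with $O(1)$ worst-case lookups [FKS84], and linear-size structures for $O(1)$-time lowest common ancestor (LCA) queries [BF00].

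## 2. Conventions

We may assume that $G=(V,E,w)$ is connected and has positive weights. Otherwise, treat components separately, and contract each zero-weight component while keeping a spanning tree of it.

If $k>\frac13\log_2n$, replace $k$ by $\max(1,\lfloor\frac13\log_2n\rfloor)$, for which $n^{1/k}=O(1)$. If $k$ is bounded by a constant, [TZ05] proves the theorem. So we assume that **$k$ exceeds a sufficiently large absolute constant**, and that
$$q:=n^{1/k}\ge8 .$$
The space budget is $O(nq)$. For a query $u\ne v$ we write $\Delta=d(u,v)$.

**Stored walks.** To *store a tree* is to record each vertex's parent edge in a dictionary keyed by the vertex and the tree.

Some trees and paths lie in auxiliary graphs made of *virtual edges*. A virtual edge is an $O(1)$-word description of a nonempty walk in $G$ between its ends. That walk has length at most the weight of the virtual edge and can be listed in $O(1)$ time per edge. The auxiliary graphs themselves are not stored. With every stored path, including every path to a tree root, we keep its true length in $G$.

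Each of our structures produces $O(1)$ candidate $u$–$v$ walks, with their lengths, in $O(1)$ time. Failed lookups are ignored. A structure *serves* a pair if some candidate has length at most $(2k-1)\Delta$. The oracle returns the shortest candidate, so it need not know which case of the analysis applies.

**Radii.** In a graph $F$, let $B(x,r)$ be the closed ball. For real $N\ge1$ define
$$r_N(x)=\min\{r:|B(x,r)|>N\},$$
with $r_N(x)=\infty$ if there is no such $r$. At most $N$ vertices are at distance less than $r_N(x)$ from $x$. We repeatedly use the Lipschitz property $r_N(y)\le r_N(x)+d_F(x,y)$.

**Vicinity tables.** For all $x,s$ with $d_F(x,s)<r_N(x)$, store the first edge of a shortest $x$–$s$ path. By the Lipschitz property, the next vertex also has an entry for $s$. So $O(N|V(F)|)$ words give shortest paths for all such pairs.

**Nets.** Let $X$ be a set of vertices with finite $r_N$. Scan $X$ in nondecreasing order of $r_N$, and select $x$ if $B(x,r_N(x))$ is disjoint from the balls already selected. The resulting *$N$-net* $A\subseteq X$ satisfies $|A|\le|V(F)|/N$, and $d_F(x,A)\le2r_N(x)$ for all $x\in X$.

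Finally, in $G$ we put
$$N_j=n^{(4/5)^j},\qquad \rho_j=r_{N_j}\qquad(j\ge0).$$
Thus $\rho_0=\infty$, and $\rho_j$ is finite and positive for $j\ge1$.

## 3. Three tools

### 3.1 Skeletons from stretch-friendly partitions

Break ties between edge weights consistently, and let $T$ be the minimum spanning tree. With $O(n)$ words (parents, depths and LCAs), we can find the length of any $T$-path in $O(1)$ time and list the path in $O(1)$ time per edge.

**Lemma 2.** Let $1\le t\le n/2$ and $\lambda=12t$. There is a graph $H$ of virtual edges on at most $n/t$ vertices of $G$, and a map $c:V\to V(H)$ fixing $V(H)$, such that for all $u,v$:

1. $d(c(u),c(v))\le d_H(c(u),c(v))\le\lambda\, d(u,v)$.
2. If $c(u)=c(v)$, then $d_T(u,v)\le\lambda\, d(u,v)$. Otherwise $d_T(u,c(u))\le\lambda\, d(u,v)/2$.

The map $c$ can be evaluated in $O(1)$ time using $O(n/t)$ words, plus $O(n)$ words shared by all $t$.

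We call $H$ a *skeleton*.

*Proof.* Following [BEG+22], we build nested partitions $\mathcal P_i$, for $2^i\le n$, into rooted subtrees of $T$. Each cluster of $\mathcal P_i$ has at least $2^i$ vertices, has depth less than $3\cdot2^i$, and satisfies:

> $(*)$ If an edge $e$ of $G$ leaves the cluster at $x$, then every edge on the $T$-path from $x$ to the root has weight at most $w(e)$.

The partition $\mathcal P_0$ consists of singletons. Call a cluster of $\mathcal P_{i-1}$ *small* if it has fewer than $2^i$ vertices. Each small cluster picks its lightest outgoing edge, which belongs to $T$. Take a maximal matching between small clusters among the picked edges.

In each matched pair, attach a cluster that picked the matching edge to the other cluster. Then attach each unmatched small cluster along its picked edge. By maximality, that edge leads to a cluster that is matched or not small. In every attachment the receiving cluster keeps its root.

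Each new cluster has at least $2^i$ vertices. A path to its root crosses at most three small clusters, or at most one small cluster and one other cluster. This gives the depth bound.

To check $(*)$, suppose $X$ is attached to $Y$ along its picked edge $f$. Nothing changes for edges leaving from $Y$. If $e$ leaves from $x\in X$, then $w(f)\le w(e)$. Walk from $x$ to the root of $X$, then to $f$, across $f$, and on to the root of $Y$. By $(*)$ for $X$ and $Y$, all these edges have weight at most $w(e)$.

Now choose $i$ with $t\le2^i<2t$, and let $c(u)$ be the root of $u$'s cluster in $\mathcal P_i$. For each edge $e=xy$ between clusters, give $H$ an edge $c(x)c(y)$ of weight $\lambda w(e)$. It represents $e$ together with the two $T$-paths to the roots. By $(*)$ this is a valid virtual edge, and item 1 follows.

For item 2, recall that every edge on the $T$-path between two vertices weighs at most their distance in $G$. If $c(u)=c(v)$, this path has fewer than $\lambda$ edges. Otherwise, let $x$ be the vertex at which a shortest $u$–$v$ path first leaves $u$'s cluster. The $T$-paths from $u$ to $x$ and from $x$ to $c(u)$ use only weights at most $d(u,v)$. Hence so does the $T$-path from $u$ to $c(u)$, which has fewer than $\lambda/2$ edges.

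Finally, number the vertices so that every cluster of every $\mathcal P_i$ is an interval. Split the numbers into blocks of length $2^i$. A block meets at most two clusters of $\mathcal P_i$, so $O(1)$ words per block determine $c$. ∎

### 3.2 Shifted covers

A *shifted cover* of a graph $F$ has a source set $S$ and parameters $(D,h,Q)$, where $D>0$, $h\ge1$ is an integer, and $Q>1$. Components without sources are ignored. Distances in this subsection are in $F$.

Draw independent shifts $\delta_s\in\{0,\dots,h-1\}$ for $s\in S$, with $\Pr[\delta_s\ge i]=Q^{-i}$ for $0\le i<h$. The *score* of $s$ at $x$ is $d(x,s)-\delta_sD$. The *winner* at $x$ is the source of least score, with ties broken by a fixed order.

For an integer $b\ge0$, let $C_s^b$ be the set of vertices at which $s$ would win if $\delta_s$ alone were increased by $b$.

**Lemma 3.**

1. If $x\in C_s^b$, then every shortest $x$–$s$ path lies in $C^b_s$, and $d(x,s)\le d(x,S)+(h-1+b)D$.
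2. If at most $N$ sources are within distance $d(x,S)+(h-1+b)D$ of $x$, then $\mathbb E\,|\{s:x\in C_s^b\}|\le Q^b(1+NQ^{-h})$.
3. If $x\in C_s^b$ and $d(x,y)\le D$, then $y\in C_s^{b+2}$.
4. If $d(u,v)\le D$, then one of the winners $s$ at $u$ and $v$ satisfies $u,v\in C_s^1$ and
$$d(u,s)+d(s,v)\le2\min\{d(u,S),d(v,S)\}+2(h-1)D+d(u,v).$$

*Proof.* (1) Moving toward $s$ along a shortest path lowers its score at least as much as any other score. For the distance bound, compare $s$ with a source nearest to $x$.

(2) Fix $s$ and all other shifts. Let $\theta\ge0$ be the least integer shift with which $s$ would win at $x$. Then $x\in C_s^b$ exactly when $\delta_s\ge\theta-b$, which has probability at most $Q^{b-\theta}$. If $\theta<h$, this bound is $Q^b$ times the conditional probability that $s$ wins. Otherwise it is at most $Q^{b-h}$. Thus
$$\Pr[x\in C_s^b]\le Q^b\Pr[s\text{ wins at }x]+Q^{b-h}.$$
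Sum over the at most $N$ sources allowed by (1).

(3) Every score changes by at most $D$ between $x$ and $y$.

(4) By symmetry, suppose the winning pair (score, source) at $u$ is lexicographically at most the one at $v$. Let $s$ be the winner at $u$. Increasing $\delta_s$ by one makes its score at $v$ at most its old score at $u$, so $v\in C_s^1$. That old score is at most $\min\{d(u,S),d(v,S)\}$, so $d(u,s)\le\min\{d(u,S),d(v,S)\}+(h-1)D$. The triangle inequality finishes the proof. ∎

By item 1, each nonempty $C_s^b$ can be stored as a shortest-path tree rooted at $s$, in $O(|C_s^b|)$ words. We also store each vertex's winner.

### 3.3 Bridges

**Lemma 4.** Let $H$ be a skeleton with parameter $\lambda$, or let $H=G$ and $\lambda=1$. For each $j\ge0$ there is a structure, the *level-$j$ bridge*, of size $O(|V(H)|+nN_j^{-1/5})$ with the following property. Given $x,y\in V(H)$ with
$$50\lambda\big(d(x,y)+\rho_{j+1}(x)\big)\le\rho_j(x),\tag{1}$$
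it produces in $O(1)$ time an $x$–$y$ walk of length at most
$$\lambda\big(d(x,y)+4\rho_{j+1}(x)+4\rho_{j+1}(y)\big).$$

*Proof.* Write $\rho=\rho_j$, $\sigma=\rho_{j+1}$ and $M=N_j/N_{j+1}=N_j^{1/5}$. Let $A$ be an $N_{j+1}$-net of $V(H)$, formed with balls of $G$. Store a shortest-path forest of $H$ rooted at $A$, and the root $p(x)$ of each vertex $x$. Then $d_H(x,p(x))\le2\lambda\sigma(x)$.

Make shortest paths in $H$ unique by an infinitesimal perturbation. Two shortest paths that meet then do so in a common subpath. Let $\Pi$ contain the shortest $a$–$b$ path in $H$ for every ordered pair $a,b\in A$ with
$$d_H(a,b)\le\rho(a)/10\quad\text{and}\quad\sigma(a)\le\rho(a)/10 .$$

*Queries.* Put $a=p(x)$, $b=p(y)$ and $z=d(x,y)+\sigma(x)$. Since $\sigma(y)\le z$, we have $d_H(a,b)\le4\lambda z$. Also $\sigma(a)\le3\lambda z$, and (1) gives $\rho(a)\ge48\lambda z$. So the $a$–$b$ path is in $\Pi$. The walk $x\to a\to b\to y$ has length at most $d_H(x,y)+2d_H(x,a)+2d_H(y,b)$, which gives the claimed bound.

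*Counting intersections.* We claim that at most $|A|M^3\le nN_j^{-1/5}$ ordered pairs of paths in $\Pi$ meet, counting each path paired with itself. For $j=0$ this holds because $|A|\le M$.

Let $j\ge1$, and suppose the paths of $(a,b)$ and $(a',b')$ meet. Then $a'$ and $b'$ are within distance $(\rho(a)+\rho(a'))/10$ of $a$. The Lipschitz property gives $\rho(a')\le\frac{11}9\rho(a)$. Hence $b,a',b'$ all lie in $B(a,\frac29\rho(a))$.

For any net vertex $g$ in this ball, every vertex of $B(g,\sigma(g))$ is within distance $2d(a,g)+\sigma(a)<\rho(a)$ of $a$. These balls are disjoint and have more than $N_{j+1}$ vertices each. So there are at most $M$ such vertices $g$, which proves the claim.

*Storing $\Pi$.* Each vertex $g$ on some path of $\Pi$ chooses one such path $P_g$ and records the edges of $P_g$ at $g$. Suppose $g$ is interior to $P\in\Pi$ and $P$ uses those same two edges. Then a traversal of $P$ leaves $g$ by the recorded edge on which it did not arrive.

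For every other $g\in P$, store the next edge, or an end marker, under the key $(P,g)$. Such a vertex $g$ is an end of the common subpath $P\cap P_g$. So there are at most two entries per ordered pair of meeting paths. ∎

## 4. All but a constant number of scales per vertex

**Proposition 5.** There are absolute constants $J,\Lambda$ and a structure of expected size $O(nq)$ that serves every pair, except possibly those for which one endpoint $u$ satisfies
$$\rho_j(u)<k\Delta\le\Lambda\rho_j(u)\quad\text{for some }1\le j<J.\tag{2}$$

*Proof.* Put $\lambda_j=12(j+1)^2$. Choose the constant $J\ge1$ so that
$$\sum_{j\ge J}51200\,\lambda_j^2(4/5)^j\le1,\tag{3}$$
and put $\Lambda=100\lambda_J$.

Let $L=\lceil\log_{5/4}k\rceil$, so that $5\le q^{4/5}\le N_L\le q$. Since $N_{j-1}=N_j^{5/4}$, we have $\sum_{j\le L}N_j^{-1/5}=O(1)$. Since $k$ is large, $L\ge J$ and $k\ge10^4\lambda_L^2$.

For $0\le j\le L$, let $(H_j,c_j)$ be the skeleton with $t=(j+1)^2$. Then $\sum_j|V(H_j)|=O(n)$. Store $T$, the maps $c_j$, the level-$j$ bridge on $H_j$ for each $j<L$, and vicinity tables in $G$ for $N=N_L$. These take $O(nq)$ words.

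If $c_j(u)=c_j(v)$ for some $j\le L$, the $T$-path serves the pair. Assume from now on that this does not happen.

When discussing level $j$, write $\lambda=\lambda_j$, $x=c_j(u)$ and $y=c_j(v)$. By Lemma 2, each of $d(u,x)$, $d(u,y)$, $d(x,y)$ and $d_{H_j}(x,y)$ is at most $\lambda\Delta$. Two $T$-paths extend any $x$–$y$ walk to a $u$–$v$ walk, adding at most $\lambda\Delta$ to its length.

**Claim A.** *If $j<L$ and $100\lambda_j\rho_{j+1}(u)\le k\Delta\le\rho_j(u)$, the level-$j$ bridge serves the pair.*

Condition (1) holds because
$$50\lambda\big(d(x,y)+\rho_{j+1}(x)\big)\le100\lambda^2\Delta+k\Delta/2\le k\Delta-\lambda\Delta\le\rho_j(x).$$
The resulting $u$–$v$ walk has length at most $10\lambda^2\Delta+8\lambda\rho_{j+1}(u)\le k\Delta$.

**Rescaled covers.** For $J\le j\le L$, give each edge $e=ab$ of $H_j$ the *rescaled length*
$$\tilde w(e)=\frac{w_{H_j}(e)}{\min\{\rho_j(a),\rho_j(b)\}}.$$
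Let $\tilde d_j$ be the resulting metric. It has two properties.

- **(i)** A walk from $a$ of rescaled length at most $1/2$ has $H_j$-length less than $\rho_j(a)$. Indeed, $\rho_j$ changes by a factor of at most $1+\tilde w(e)$ across an edge $e$. So it stays at most $\exp(1/2)\rho_j(a)<2\rho_j(a)$ along the walk.
- **(ii)** If $d_{H_j}(a,b)\le\rho_j(a)/2$, then $\tilde d_j(a,b)\le2d_{H_j}(a,b)/\rho_j(a)$. Indeed, $\rho_j\ge\rho_j(a)/2$ along a shortest $a$–$b$ path in $H_j$.

Independently for each such $j$, take a shifted cover of the rescaled $H_j$. All vertices are sources, and the parameters are
$$D_j=400\lambda_j^2/k,\qquad h_j=\lfloor1/(8D_j)\rfloor,\qquad Q_j=N_j^{2/h_j}.$$
Then $h_j\ge3$, $h_j\ge1/(16D_j)$ and $(h_j+3)D_j\le1/4$.

Let $m_j(u)$ be the number of sources $s$ with $c_j(u)\in C_s^4$. By (i), Lemma 3(2) applies with $N=N_j$, and gives
$$\mathbb E\,m_j(u)\le N_j^{8/h_j}(1+1/N_j)\le q^{51200\lambda_j^2(4/5)^j}(1+1/N_j).$$
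By independence and (3),
$$\mathbb E\prod_{j=J}^Lm_j(u)=O(q).\tag{4}$$
Store the trees of all sets $C_s^2$. Since $C_s^2\subseteq C_s^4$, their expected total size is $O(q\sum_j|V(H_j)|)=O(nq)$.

**Claim B.** *If $J\le j\le L$ and $k\Delta\le100\lambda_j\rho_j(u)$, then $\tilde d_j(x,y)\le D_j$.*

Here $\lambda\Delta\le\rho_j(u)/100$. So $\rho_j(x)\ge\rho_j(u)/2$ and $d_{H_j}(x,y)\le\rho_j(x)/2$. By (ii), $\tilde d_j(x,y)\le4\lambda\Delta/\rho_j(u)\le D_j$.

**Claim C.** *If $\rho_j(u)\le k\Delta$ and $x,y\in C_s^2$ at level $j$, the walk through $s$ serves the pair.*

By Lemma 3(1), the walk $x\to s\to y$ has rescaled length at most $2(h_j+1)D_j\le1/2$. By (i), the $u$–$v$ walk has length at most $\rho_j(x)+\lambda\Delta\le(k+2\lambda)\Delta\le(2k-1)\Delta$.

**Finding the level in constant time.** Fix the covers and proceed in rounds. Initially every vertex of $G$ is *active*. In each round, independently for each level $j\in[J,L]$, order the sources uniformly at random. The level-$j$ *label* of a vertex $v$ is the first source $s$ with $c_j(v)\in C_s^2$. So each vertex receives a string of $L-J+1$ labels.

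Store a compacted trie of the active vertices' strings, with an LCA structure and a pointer from each active vertex to its leaf. A node keeps only the length and the last label of its string. The space is therefore linear in the number of active vertices.

A vertex $u$ *settles* in this round if, at every level $j$, the winner at $c_j(u)$ comes first among the $m_j(u)$ sources counted above. Settled vertices are inactive in later rounds. An active $u$ settles with probability $1/\prod_jm_j(u)$. By (4) it is active for $O(q)$ rounds in expectation, so the tries have expected total size $O(nq)$.

Suppose $u$ settles in some round and $\tilde d_j(x,y)\le D_j$. Then $u$ and $v$ have the same level-$j$ label in that round. To see this, let $s$ be the winner at $x$, which is the label of $u$. By Lemma 3(3), $y\in C_s^2$, and every $s'$ with $y\in C_{s'}^2$ has $x\in C_{s'}^4$. So $s$ is also the label of $v$.

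**The query.** Name the endpoints so that $u$ settles no later than $v$, and use the trie of the round in which $u$ settles. One LCA query gives the first level $i$ at which the labels differ, with $i=L+1$ if there is none. If $i>J$, it also gives the common label at level $i-1$. By Claim B and the previous paragraph,
$$i\le L\quad\Longrightarrow\quad k\Delta>100\lambda_i\rho_i(u).\tag{5}$$

The query tries the $T$-path, the vicinity table, and the bridges of levels $0,\dots,J-1$. It also tries the bridge and the common label of level $i-1$, when they exist. There are four cases.

- If $i>J$ and $\rho_{i-1}(u)\le k\Delta$, Claim C applies at level $i-1$.
- If $J<i\le L$ and $k\Delta<\rho_{i-1}(u)$, Claim A applies at level $i-1$, by (5).
- If $i=L+1$ and $k\Delta<\rho_L(u)$, the vicinity table gives a shortest path.
- If $i=J$, take the largest $j<J$ with $k\Delta\le\Lambda\rho_j(u)$. It exists because $\rho_0=\infty$. By maximality or by (5), $k\Delta>\Lambda\rho_{j+1}(u)$. If $k\Delta\le\rho_j(u)$, Claim A applies. Otherwise $j\ge1$ and (2) holds. ∎

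## 5. Far pairs

Put
$$\kappa=\lceil k/2\rceil,\qquad N_*=(4q)^\kappa,\qquad\rho_*=r_{N_*}\text{ in }G.$$
Since $q\ge8$ and $k>5$, we have $N_*<n$. So $\rho_*$ is finite.

**Proposition 6.** A structure of size $O(nq)$ serves every pair with $\rho_*(u)\le(\kappa-2)\Delta$.

*Proof.* Let $K\ge1$ be the least index with $N_K\le2^k\sqrt q$. Both $K=O(\log k)$ and $K=O(\log\log q)$ hold. Store the bridges of levels $0,\dots,K-1$ on $G$ itself, in $O(nK)=O(nq)$ words. Put $\eta=1/(1600kK)$.

**Claim.** *Any distinct vertices $a,b$ are joined by a walk of length at most $(1+1/k)\,d(a,b)$ that consists of $O(\eta^{-K}N_K)$ edges and bridge walks.*

Fix a shortest $a$–$b$ path and put $\ell_j=\eta^jd(a,b)$. A *$j$-piece* is a subpath of length at most $\ell_j$ all of whose vertices have $\rho_j\ge100\ell_j$. The whole path is a $0$-piece.

For $j<K$, process each $j$-piece as follows. Mark its vertices with $\rho_{j+1}<100\ell_{j+1}$. If there are any, let $x$ and $y$ be the first and the last. Then
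$$50\big(d(x,y)+\rho_{j+1}(x)\big)\le50(1+100\eta)\ell_j\le100\ell_j\le\rho_j(x).$$
So we may replace the subpath from $x$ to $y$ by a level-$j$ bridge walk, adding at most $800\ell_{j+1}$ to the length. If $x=y$, no replacement is needed.

The remaining vertices of the piece form at most two unmarked subpaths. Cut these greedily into maximal subpaths of length at most $\ell_{j+1}$, separated by single edges. These subpaths are $(j+1)$-pieces. Keep all connecting edges explicitly.

An unmarked subpath of length $z$ yields at most $1+z/\ell_{j+1}$ pieces. So the number $b_j$ of $j$-pieces produced satisfies $b_0=1$ and $b_{j+1}\le2b_j+\eta^{-(j+1)}$. By induction, $b_j\le2\eta^{-j}$. The total added length is at most
$$\sum_{j<K}800\,b_j\ell_{j+1}\le1600\eta K\,d(a,b)=d(a,b)/k .$$
A $K$-piece is shorter than $\rho_K$ of its first vertex, so it has at most $N_K$ vertices. Keep its edges explicitly. This proves the claim.

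By random sampling, there is a set $A$ of $O((n/N_*)\ln n)$ *landmarks* that meets every ball $B(x,\rho_*(x))$. Store a shortest-path forest rooted at $A$, and each vertex's root. For every pair of landmarks, store the description given by the claim.

We have $N_*^2\ge4^kn$, $\ln n=k\ln q$ and $\eta^{-K}=2^{O(\log^2k)}$. So the descriptions occupy
$$O\big(n4^{-k}k^2\ln^2q\big)\cdot2^{O(\log^2k)}\cdot2^k\sqrt q=O(nq)$$
words.

For a query, let $a,b$ be the landmarks nearest to $u,v$. Then
$$d(u,a)+d(v,b)\le2\rho_*(u)+\Delta\le(k-2)\Delta,$$
so $d(a,b)\le(k-1)\Delta$. The walk $u\to a\to b\to v$ has length at most $(k-2)\Delta+(1+1/k)(k-1)\Delta\le(2k-2)\Delta$. ∎

## 6. A narrow range of distances

Put $\gamma=2^{1/(10k)}\le1+1/(10k)$.

**Proposition 7.** Let $F$ be an induced subgraph of $G$ with $m$ vertices, and let $D>0$. A structure of expected size $O(mq)$ serves every pair with $d_F(u,v)=\Delta\in[D/\gamma,D]$.

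*Proof.* Work in $F$. Call a vertex $x$ *dense* if $r_q(x)\le D/8$. We distinguish two kinds of pairs.

**Pairs with a dense vertex on a shortest path.** Let $Z$ be a $q$-net of the dense vertices. Then $|Z|\le m/q\le q^{k-1}$, and every dense vertex is within distance $D/4$ of $Z$.

Take a shifted cover with sources $Z$ and parameters $(D,k-1,q)$, and store the trees of the sets $C_s^1$. By Lemma 3(2), their expected total size is at most $2mq$.

For these pairs, $\min\{d_F(u,Z),d_F(v,Z)\}\le\Delta/2+D/4$. Lemma 3(4) gives a walk of length at most
$$2\Delta+(2k-\tfrac72)D\le(2k-\tfrac32+\tfrac15)\Delta\le(2k-1)\Delta .$$

**The other pairs.** Let $\Gamma$ be the graph on $V(F)$ whose edges are the other pairs in the range, weighted by their distances. Store vicinity tables in $F$ for $N=q$.

Every edge of $\Gamma$ is now a virtual edge. To see this, follow a shortest path between its ends. From the current vertex $x$, jump to the last path vertex within distance $D/8<r_q(x)$, using the vicinity table. Then take the next edge of the path explicitly. Every step but the last advances by more than $D/8$, so $O(1)$ words describe the walk.

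It remains to serve the edges of $\Gamma$. We work in rounds on a set $U$, initially $V(F)$. In a round, let $r$ be the function $r_N$ of the graph $\Gamma[U]$, for $N=q^{k-1}\ge|U|/q$.

Choose a set $A\subseteq U$ of at most $\lceil q\rceil$ vertices. Call $u$ *good* if $r(u)=\infty$ or $d_{\Gamma[U]}(u,A)\le r(u)$. With $\lceil q\rceil$ uniform samples, each vertex is good with probability at least $1-1/e$. So we can choose $A$ to make at least half of $U$ good.

Store a shortest-path tree in $\Gamma[U]$ from each $a\in A$, and each vertex's nearest member of $A$. Consider an edge $uv$ of $\Gamma[U]$ with weight $\Delta$. If $u$ is good and $r(u)\le(k-1)\Delta$, the walk through the member of $A$ nearest to $u$ has length at most $(2k-1)\Delta$.

Call an edge $e$ of $\Gamma[U]$ *thin* if it has an endpoint $z$ with $r(z)>(k-1)w_\Gamma(e)$. Every edge with a good endpoint is already served or is thin. In the graph of thin edges, repeat the following until no edge remains.

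1. Take a heaviest remaining edge $e$, with an endpoint $z$ as above. Let $B_i$ be the set of vertices within $i$ remaining edges of $z$.
2. Choose $0\le i\le k-2$ with $|B_{i+1}|\le q|B_i|$. Such an $i$ exists because all of $B_{k-1}$ is within distance $(k-1)w_\Gamma(e)<r(z)$ of $z$, so that $|B_{k-1}|\le q^{k-1}$.
3. Store a breadth-first tree of $B_{i+1}$ rooted at $z$. Make it the *home tree* of the vertices of $B_i$, and remove $B_i$ from the graph of thin edges.

These trees have total size at most $q|U|$. Both ends of a thin edge lie in the home tree of an endpoint that was removed first. The walk between them through the root has at most $2k-3$ edges of $\Gamma$. Its length is at most $(2k-3)D\le(2k-1)\Delta$.

The round thus uses $O(q|U|)$ words and serves every edge of $\Gamma[U]$ with a good endpoint. Remove the good vertices from $U$ and start the next round. Since $|U|$ at least halves, the total size is $O(mq)$.

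Each vertex records the round in which it leaves $U$. A query uses the earlier round of its two endpoints. For each endpoint it tries the nearest member of $A$ and the home tree. ∎

## 7. Proof of Theorem 1

Build the structures of Propositions 5 and 6.

**Scales.** A *scale* is a number $\gamma^i$ with $i\in\mathbb Z$. Every power of two is a scale. Let $\mathcal L(u)$ be the set of scales $D$ that satisfy at least one of the following:

- **(a)** $(\kappa-3)D\le\rho_*(u)\le(\kappa+3)D$;
- **(b)** $D$ is a power of two, and $\rho_j(u)\le kD\le2\Lambda\rho_j(u)$ for some $1\le j<J$.

Define
$$W_D=\bigcup_{u:\,D\in\mathcal L(u)}B(u,D),\qquad W'_D=\{x\in W_D:\rho_*(x)>\kappa D\}.$$

Every vertex $x$ lies in $O(1)$ sets $W_D$. Indeed, if $x\in W_D$, the Lipschitz property gives one of two alternatives.

- $\rho_*(x)/D\in[\kappa-4,\kappa+4]$. The ratio of these bounds is $1+O(1/k)$, which allows $O(1)$ scales.
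- $D$ is a power of two and $\rho_j(x)/D\in[k/(4\Lambda),2k]$ for some $1\le j<J$; here we use $k\ge4\Lambda$. This also allows $O(1)$ scales.

Hence $\sum_D|W_D|=O(n)$. Since $u\in W_D$ whenever $D\in\mathcal L(u)$, we also have $|\mathcal L(u)|=O(1)$.

**Local structures.** For each nonempty $W_D$, build two structures.

1. The structure of Proposition 7 for $G[W_D]$ and $D$.
2. The trees of the sets $C_s^1$ in a shifted cover of $G[W'_D]$, with all vertices as sources and parameters $(D,\kappa,4q)$.

Every ball of radius $\kappa D$ in $G[W'_D]$ has at most $N_*=(4q)^\kappa$ vertices. By Lemma 3(2), each vertex is in at most $8q$ of these trees in expectation. So the whole oracle has expected size $O(nq)$.

A query consults the structures of Propositions 5 and 6, and the local structures for the scales in $\mathcal L(u)\cup\mathcal L(v)$. This takes $O(1)$ time.

**Stretch.** Suppose neither Proposition 5 nor Proposition 6 serves the pair. Name the endpoints so that $u$ satisfies (2). Then also $\rho_*(u)>(\kappa-2)\Delta$.

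Let $D_*$ be the largest scale with $(\kappa+2)D_*\le\rho_*(u)$. Since $(\kappa+2)\gamma\le\kappa+3$, condition (a) gives $D_*\in\mathcal L(u)$.

*Case 1: $\Delta>D_*$.* Let $D$ be the smallest scale that is at least $\Delta$. Since $D>D_*$, we have $\rho_*(u)<(\kappa+2)D$. Also $\rho_*(u)>(\kappa-2)D/\gamma\ge(\kappa-3)D$. So $D\in\mathcal L(u)$. A shortest $u$–$v$ path lies in $B(u,D)\subseteq W_D$, and Proposition 7 serves the pair.

*Case 2: $\Delta\le D_*$.* Let $D$ be the smaller of $D_*$ and the power of two in $[\Delta,2\Delta)$. By (2), that power of two satisfies (b). So $D\in\mathcal L(u)$ and $\Delta\le D<2\Delta$.

Every $x\in B(u,D)$ has $\rho_*(x)\ge(\kappa+1)D$, so a shortest $u$–$v$ path lies in $W'_D$. Lemma 3(4) gives a walk of length at most
$$2(\kappa-1)D+\Delta\le(k-1)\cdot2\Delta+\Delta=(2k-1)\Delta .$$

Thus every pair is served. The chosen walk is a concatenation of stored paths and $T$-paths, and is listed in $O(1)$ time per edge.

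The stretch and the query time do not depend on the random shifts and orders. The sampled sets in §5 and §6 are verified during preprocessing. Every step takes expected polynomial time, with arithmetic at unit cost. Repeating the construction until its size is at most twice the bound on its expectation gives size $O(nq)=O(n^{1+1/k})$ in the worst case. ∎
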